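\documentclass[11pt]{article}
\usepackage[textwidth=6in,textheight=9in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{para}[theorem]{}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qal}{\mathbb{Q}^{\mathrm{al}}}
\newcommand{\Mot}{\mathsf{Mot}}
\newcommand{\Chow}{\mathsf{Chow}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
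\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Weil cohomology over finite fields: the question of Kontsevich}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no Weil cohomology theory in nonzero characteristic has coefficients in a number field, not even over the prime field, and so answer a question of Kontsevich. For abelian varieties over a finite field, we determine exactly which fields can serve as coefficients.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\hfill\begin{minipage}{4.5in}
\emph{On pourrait imaginer l'existence d'une cohomologie de Weil initiale, \`a coefficients dans $\Q$ et s'envoyant vers toutes les cohomologies $l$-adiques\,: c'est impossible par l'observation de Serre\,\ldots}\footnotemark\\
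\hspace*{3in}Kahn 2016, \S6.
\end{minipage}
\footnotetext{One might imagine that there is an initial Weil cohomology, with coefficients in $\Q$ and mapping to all the $l$-adic cohomologies: this is impossible by Serre's observation\,\ldots}
\bigskip

The zeta function of a variety over a finite field has rational coefficients, but the cohomology theories used to compute it have $\ell$-adic or $p$-adic coefficients. The usual explanation is Serre's: the endomorphism algebra of a supersingular elliptic curve over an algebraic closure $\F$ of $\F_p$ cannot act on a two-dimensional vector space over $\Q$. When applied to all simple abelian varieties over $\F$, this argument excludes every number field. Over a \emph{finite} field it does not. The endomorphism algebras of the abelian varieties over $\F_{p^f}$ are split by any totally imaginary number field whose residue degrees at $p$ are divisible by $f$. Over $\F_p$, they are all split by $\Q[i]$.

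In 2006, Kontsevich asked whether the category of motives over $\F_p$ has a fibre functor over some number field. The question is recorded and studied in Milne 2006. Assuming the Tate conjecture, Milne showed that the finitely generated categories of motives of weight zero have fibre functors over every completion of $\Q$. He reduced the existence of a $\Q$-valued fibre functor on such a category to the existence of a certain cyclic extension of $\Q$, which he left as his Question 6.5. For the whole category of motives of weight zero, he reported a heuristic argument of Kontsevich against a $\Q$-valued fibre functor. We know of no later progress. Thus there were three problems:
\begin{itemize}
\item decide whether a number field can be a coefficient field;
\item find all the coefficient fields;
\item decide what happens for finitely generated categories of motives.
\end{itemize}

Let $k$ be a finite field. After some preliminaries in Section 1, we attach in Section 2 a character
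\[
\chi\colon\Gal(K^{\mathrm{al}}/K)\to\hat\Z
\]
to each Weil cohomology over $k$ with coefficients in $K$. It records the cohomology of the varieties of dimension zero. The abelian varieties over the extensions of $k$ force $\chi$ to satisfy a family of identities in Brauer groups, and we call a character satisfying them \emph{admissible}.

In Section 3 we show that, over a number field, an admissible character would be nonzero and everywhere unramified, which is impossible. More generally, we prove the following.

\begin{quote}
\textbf{Theorem A} (\ref{thmA}). \emph{Let $K$ be the coefficient field of a Weil cohomology theory on the abelian varieties over the finite extensions of $k$, regarded as $k$-schemes. If $K$ is algebraic over a finitely generated field $K_0$, then $[K:K_0]$ is divisible by every positive integer. In particular, $K$ is not finitely generated over $\Q$.}
\end{quote}

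\noindent A Weil cohomology over any field of characteristic $p$ gives one over $\F_p$ by base change, and so the conclusion holds for every base field of nonzero characteristic. The theorem is sharp (see \S6.3).

In Section 4 we prove that there is no other obstruction.

\begin{quote}
\textbf{Theorem B} (\ref{thmB}). \emph{Let $K$ be any field of characteristic zero. Every admissible character arises from a $K$-valued fibre functor on the category of abelian motives over $k$, and it determines the fibre functor up to isomorphism on each finitely generated subcategory.}
\end{quote}

\noindent When $K$ is algebraic over $\Q$, admissibility is equivalent to a list of ramification conditions, which we give in Section 5.

In the last section we show that the obstruction in Theorem A cannot be detected with finitely many abelian varieties over $\F_p$.

\begin{quote}
\textbf{Theorem C} (\ref{thmC}). \emph{Every finitely generated category of abelian motives over $\F_p$ has a fibre functor over every totally imaginary number field.}
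\end{quote}

\noindent We also show there that Milne's Question 6.5 has a negative answer (\ref{q65}).

Theorem A and the answer to Milne's question use only classical results. Theorems B and C use the Tate conjecture for abelian varieties over finite fields. This follows from Milne 1999 and the recent proof of the Hodge conjecture for CM abelian varieties in the preprint OpenAI 2026; see Milne 2026 for an account.

\subsection*{Earlier work}

The closest earlier work is Milne 2006. The idea of studying a fibre functor through its restriction to the Artin motives, and of expressing the obstruction by cyclic algebras, appears there (5.2, 5.4) for finitely generated categories of weight zero and $K=\Q$. The proof of our Proposition \ref{necessary} imitates the computation of the $p$-adic invariants of an endomorphism algebra from a Dieudonn\'e module (Waterhouse and Milne 1971). The gerbes in \S1.1 are those of the quotient categories of Milne 2007. Lemma \ref{torus} is a variant of known results on the Weil-number torus (Langlands and Rapoport 1987; Milne 1994, \S3; Milne 2003, \S3).

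\subsection*{Notations and conventions}

The field $k$ has $q=p^f$ elements, and $k_n$ is its extension of degree $n$ in $\F$. The letter $K$ always denotes a field of characteristic zero, and $\Gamma_K$ denotes its absolute Galois group. We regard algebraic numbers as complex numbers, and we write $\iota$ or a bar for complex conjugation.

Characters of profinite groups are continuous. For a character $\chi$ with values in $\hat\Z$, we write $\chi_n$ for its reduction modulo $n$ and $\chi^{(r)}$ for its component in $\Z_r$ ($r$ a prime).

Let $E$ be a finite extension of $\Q_l$. The reciprocity map $\rec_E$ sends prime elements to arithmetic Frobenius elements. We define $\lambda_E\colon E^\times\to\Z$ by
\[
\lambda_E=\ord_p\circ\Nm_{E/\Q_p}\quad\text{if }l=p,\qquad\qquad\lambda_E=0\quad\text{if }l\neq p.
\]
We let $\deg\colon\Gamma_{\Q_p}\to\hat\Z$ be the unramified character taking the value $1$ on an arithmetic Frobenius element. Thus $\deg\circ\rec_E=\lambda_E$ when $l=p$.

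\section{Preliminaries}

\subsection{Extending a fibre functor}

\begin{para}\label{ext}
Let $\mathsf T$ be a tannakian category over $\Q$, let $\mathsf T_0$ be a full tannakian subcategory stable under subquotients, and let $\omega_0$ be a $K$-valued fibre functor on $\mathsf T_0$. An \emph{extension} of $\omega_0$ over a $K$-algebra $R$ is an $R$-valued fibre functor $\omega$ on $\mathsf T$ together with an isomorphism $\omega|\mathsf T_0\to R\otimes_K\omega_0$. Any two fibre functors are locally isomorphic for the fpqc topology, and $\underline{\Aut}^\otimes(\omega)\to\underline{\Aut}^\otimes(\omega|\mathsf T_0)$ is faithfully flat (Deligne 1990, \S1; Deligne and Milne 1982, 2.21). Therefore the extensions of $\omega_0$ form a gerbe over $K$. If $\mathsf T_0$ consists of the objects on which a central torus $P$ of the fundamental group acts trivially, then the gerbe is banded by $P_K$.
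\end{para}

\begin{lemma}\label{neutral}
Let $\mathcal E$ be a gerbe over $K$ banded by a torus $P$, and let
\[
1\to P\xrightarrow{\ x\ }\Res_{B/K}\Gm\to\Res_{B'/K}\Gm\to1
\]
be exact, where $B$ and $B'$ are \'etale $K$-algebras ($B'=0$ is allowed). Suppose that to each object $y$ of $\mathcal E$ over a $K$-algebra $R$ there is attached an invertible $R\otimes_KB$-module $\mathcal L(y)$, functorially in $y$ and $R$. If each $g\in P(R)=\Aut(y)$ acts on $\mathcal L(y)$ as $x(g)$, then $\mathcal E$ has an object over $K$.
\end{lemma}

\begin{proof}
Consider the pairs $(y,b)$ with $b$ a generator of $\mathcal L(y)$. They exist locally. They have no nontrivial automorphisms because $x$ is injective, and so their isomorphism classes form an fpqc sheaf. The group $\Res_{B/K}\Gm$ acts on this sheaf through $b$, and the action is locally transitive with stabilizer $P$. The sheaf is therefore a torsor under $\Res_{B'/K}\Gm$, and it has a $K$-point by Hilbert's Theorem 90.
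\end{proof}

\subsection{Cyclic algebras}

Let $L$ be a Galois $K$-algebra with group $\Z/n\Z$, and let $\sigma$ be the action of $1$. Its isomorphism class corresponds to the character $\chi\colon\Gamma_K\to\Z/n\Z$ such that $\gamma\circ\phi=\phi\circ\sigma^{\chi(\gamma)}$ for all $\phi\colon L\to K^{\mathrm{al}}$. Let $K'$ be a finite product of extensions of $K$, and let $a\in K'^\times$. We write $(\chi,a)$ for the class in $\Br(K')$ of the cyclic algebra
\[
\bigoplus\nolimits_{0\le i<n}(L\otimes_KK')\,t^i,\qquad tb=\sigma(b)t,\qquad t^n=a.
\]
The symbol is a cup product (Serre 1962, XIV \S1). Hence it is bilinear and satisfies the projection formula for corestriction. If $\chi$ is the reduction of a character $\chi'$ with values in $\Z/N\Z$, then $(\chi,a)=(N/n)(\chi',a)$. Over a local field $E$,
\begin{equation}\label{inv}
\inv_E(\chi,a)=\chi(\rec_Ea)/n.
\end{equation}

\subsection{Weil numbers}

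A \emph{Weil $q$-number of weight $m$} is an algebraic number $\pi$, integral over $\Z[1/p]$, all of whose conjugates have absolute value $q^{m/2}$. It lies in a CM-field and is a unit away from $p$. The Weil $q$-numbers of all integer weights form a group $W(q)$. Those of weight zero form a subgroup $U$, which does not depend on $q$.

For $\pi\in W(q)$ of weight $m$, let $\delta_q(\pi)\in\Br(\Q[\pi])$ be the class with
\begin{equation}\label{delta}
\inv_E\delta_q(\pi)=\begin{cases}\lambda_E(\pi)/f&\text{if $E$ is nonarchimedean,}\\ m/2&\text{if }E=\R,\end{cases}
\end{equation}
at the completions $E$ of $\Q[\pi]$. It exists because the nonarchimedean terms add up to $m[\Q[\pi]:\Q]/2$, and the number of real places has the same parity as the degree. Formula (\ref{delta}) remains true for all finite extensions of the completions. It follows that $\delta_q(\pi\pi')=\delta_q(\pi)+\delta_q(\pi')$ over any field containing $\pi$ and $\pi'$.

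\begin{para}\label{HT}
We recall the theorem of Honda and Tate (Tate 1968). Each algebraic integer $\pi\in W(q)$ of weight one is the Frobenius endomorphism of a simple abelian variety $A$ over $\F_q$. The division algebra $D=\End(A)\otimes\Q$ has centre $Z=\Q[\pi]$ and class $\delta_q(\pi)$. If $[D:Z]=d^2$, then $V_\ell A$ is free of rank $d$ over $\Q_\ell\otimes Z$ for every $\ell\ne p$.
\end{para}

\begin{lemma}\label{dense}
Let $E$ be a finite extension of $\Q_l$, and let $U_E$ be the group of elements of $E$ that are Weil numbers of weight zero. Then $U_E$ is dense in $\mathcal O_E^\times$ if $l\neq p$, and it is dense in $E^\times$ if $l=p$.
\end{lemma}

\begin{proof}
Let $a\ne\pm1$ be an element of the group in question, and let $t=a+a^{-1}$. Let $\mathcal G$ be the set of monic polynomials in $\Z[1/p][T]$ whose complex roots all lie in the interval $(-2,2)$. It suffices to find a $g\in\mathcal G$ with a root $t'\in E$ arbitrarily close to $t$. Indeed, $a$ is a simple root of $T^2-tT+1$, so $T^2-t'T+1$ then has a root in $E$ close to $a$, and this root lies in $U_E$.

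Let $h\in\Z_l[T]$ be a separable polynomial with $h(t)=0$, say of degree $d$. When $l\ne p$, the element $t$ is integral, and we take $h$ to be monic. Every polynomial of degree at most $d+1$ that is $l$-adically close enough to $h$ has a root in $E$ close to $t$. On the other hand, the monic real polynomials of a given degree with distinct roots, all in $(-2,2)$, form a nonempty open set.

When $l\neq p$, the existence of $g$ now follows from the density of $\Z[1/p]$ in $\Z_l\times\R$. When $l=p$, fix a large integer $B$, and consider the polynomials
\[
g=T^{d+1}+p^{-N}h_1,\qquad h_1\in\Z[T],\quad\deg h_1\le d,\quad h_1\equiv h\bmod p^B.
\]
Each of their lower coefficients runs over a coset of $p^{B-N}\Z$. Hence one of them lies in $\mathcal G$ for some large $N\ge B$, and it satisfies $p^Ng\equiv h\bmod p^B$.
\end{proof}

\subsection{The Weil-number torus}

Let $X=W(q)/\mu_\infty$, where $\mu_\infty$ is the group of all roots of unity. As a $\Gamma_\Q$-module, $X=\Z x_0\oplus U/\mu_\infty$, where $x_0$ is the class of $q^{1/2}$. An element $u$ of $U$ defines the function $w\mapsto\ord_w(u)/\ord_w(q)$ on the $p$-adic primes of the union of all CM-fields. This identifies $U/\mu_\infty$ with the group of locally constant $\Q$-valued functions $\phi$ that are \emph{odd}, that is, such that $\phi(\iota w)=-\phi(w)$. The map is injective by Kronecker's theorem. It is surjective because $U$ is divisible and contains $a/\bar a$ whenever $a$ generates a power of a $p$-adic prime ideal of a CM-field.

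Let $M$ be a CM-field, finite and Galois over $\Q$, containing an imaginary quadratic field in which $p$ splits. Then $\iota$ acts without fixed points on the set $\Sigma$ of $p$-adic primes of $M$. For an integer $s\ge2$, let
\[
Y(M,s)=\Z x_0\oplus\{\text{odd functions }\Sigma\to\tfrac1s\Z\}.
\]
We call these the \emph{standard} subgroups of $X$. Every finite subset of $X$ lies in one of them. Fix $w\in\Sigma$, let $Z\subset M$ be its decomposition field, and let $Z^+$ be the subfield of $Z$ fixed by $\iota$. Writing $1_w$ for the characteristic function of $w$, we put
\[
x_1=x_0+(1_w-1_{\iota w})/s.
\]
The stabilizer of $x_1$ in $\Gamma_\Q$ is $\Gamma_Z$. We write $P_Y$ for the torus over $\Q$ with character group $Y$.

\begin{lemma}\label{torus}
Let $Y=Y(M,s)$.
\begin{enumerate}
\item The characters $x_0$ and $x_1$ give an exact sequence
\[
1\to P_Y\to\Gm\times\Res_{Z/\Q}\Gm\xrightarrow{(a,b)\mapsto b\bar b/a^2}\Res_{Z^+/\Q}\Gm\to1.
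\]
\item Let $Y'=Y(M',s')$ with $M\subset M'$ and $2s\mid s'$. For every $K$, the map $H^1(K,P_{Y'})\to H^1(K,P_Y)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On character groups, the first map is the homomorphism $\Z\oplus\Z[\Sigma]\to Y$ sending $(1,0)$ to $x_0$ and $(0,\gamma w)$ to $\gamma x_1$. It is surjective. The elements $(-2,w'+\iota w')$, one for each orbit of $\iota$ in $\Sigma$, form a basis of its kernel.

(b) We have $P_Y=\Gm\times T$, where $T$ is the kernel of the norm map from $\Res_{Z/\Q}\Gm$ to $\Res_{Z^+/\Q}\Gm$. Therefore
\[
H^1(K,P_Y)=H^1(K,T)=(K\otimes Z^+)^\times/\Nm(K\otimes Z)^\times,
\]
which is killed by $2$. Write $P_{Y'}=\Gm\times T'$ in the same way. Since $2s\mid s'$, the character group of $T$ is contained in twice that of $T'$. Hence $T'\to T$ is the square of a homomorphism, and it induces zero on $H^1$.
\end{proof}

\section{The character of a cohomology theory}

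\subsection{Realizations}

Let $\mathcal A(k)$ be the class of smooth projective $k$-schemes each of whose connected components is a product of an abelian variety and projective spaces over some $k_n$. It contains the schemes $\Spec k_n$. Let $\Chow(k)$ and $\Mot(k)$ be the $\Q$-linear categories of motives based on $\mathcal A(k)$, for rational and numerical equivalence respectively. With the usual change of signs in its commutativity constraint, $\Mot(k)$ is a semisimple tannakian category (Jannsen 1992). Its objects are the \emph{abelian motives} over $k$. In both categories, the $q$-power Frobenius maps define a tensor automorphism $F$ of the identity functor.

\begin{definition}
A \emph{realization} over $K$ is a $\Q$-linear tensor functor from $\Chow(k)$ to the category of finite-dimensional $\Z/2\Z$-graded $K$-vector spaces, with the Koszul rule of signs.
\end{definition}

A Weil cohomology theory on $\mathcal A(k)$ with coefficients in $K$ defines a realization (Andr\'e 2004, 4.2.5); no Lefschetz theorem is needed for this. A $K$-valued fibre functor $\omega$ on $\Mot(k)$ defines a Weil cohomology theory by the rule $H^i(V)=\omega(h^iV)$.

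\begin{para}
Let $H$ be a realization over $K$. The motive $R_n=h(\Spec k_n)$ is a commutative algebra of rank $n$ in $\Chow(k)$, on which $F^n=1$. The map
\[
R_n\otimes R_n\to\prod\nolimits_{i\in\Z/n\Z}R_n,\qquad a\otimes b\mapsto(a\cdot F^ib)_i,
\]
is an isomorphism. The space $L_n=H(R_n)$ has no odd part because $\bigwedge^{n+1}R_n=0$. Thus $(L_n,F)$ is a Galois $K$-algebra with group $\Z/n\Z$. The characters of these algebras are compatible, and so they define a character
\[
\chi_H\colon\Gamma_K\to\hat\Z.
\]
\end{para}

\begin{example}
For $\ell$-adic cohomology, $\chi_H=0$. For crystalline cohomology, $K$ and $L_n$ are the unramified extensions of $\Q_p$ of degrees $f$ and $fn$, and $\chi_H=\deg/f$.
\end{example}

\subsection{Admissible characters}

\begin{definition}
A character $\chi\colon\Gamma_K\to\hat\Z$ is \emph{admissible} (for $k$) if
\begin{equation}\label{adm}
(\chi_n,\pi)=\delta_{q^n}(\pi)\quad\text{in }\Br(K\otimes\Q[\pi])
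\end{equation}
for all $n\geq1$ and all algebraic integers $\pi\in W(q^n)$ of weight one.
\end{definition}

The case $n=1$ of (\ref{adm}) is Serre's condition.

\begin{para}\label{module}
Let $\pi\in W(q^n)$ be an algebraic integer of weight one. Let $A$ be the corresponding simple abelian variety over $k_n$, and let $D$, $Z$, $d$ be as in \ref{HT}. The algebra $D^{\mathrm{op}}$ acts on the Chow motive $h^1(A)$ (Scholl 1994, \S4). Let $N(\pi)$ be $h^1(A)$ regarded as a motive over $k$, so that it is a summand of the motive of the $k$-scheme $A$.

The motive $N(\pi)$ is an $R_n$-module, and the action of $D^{\mathrm{op}}$ is $R_n$-linear. The automorphism $F$ of $N(\pi)$ commutes with $D^{\mathrm{op}}$, is semilinear with respect to the automorphism $F$ of $R_n$, and satisfies $F^n=\pi$. Consequently, $H(N(\pi))$ is a graded module over
\begin{equation}\label{C}
C(\pi)=\Bigl(\bigoplus\nolimits_{0\le i<n}(L_n\otimes Z)F^i\Bigr)\otimes_ZD^{\mathrm{op}}.
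\end{equation}
This is an Azumaya algebra of degree $nd$ over $K\otimes Z$, and its class is $((\chi_H)_n,\pi)-\delta_{q^n}(\pi)$.
\end{para}

\begin{proposition}\label{necessary}
The character of a realization is admissible.
\end{proposition}

\begin{proof}
We have to show that $C(\pi)$ is split. The trace of $z\in Z$ on $N(\pi)$ is a rational number, and every realization preserves it. The $\ell$-adic realization of $N(\pi)$ is odd, and as a $Z$-module it is a sum of $n$ copies of the dual of $V_\ell A$. Hence the trace is $-nd\Tr_{Z/\Q}(z)$.

Write $K\otimes Z$ as a product of fields $K_j$, and let $C(\pi)=\prod C_j$ and $H(N(\pi))=\bigoplus V_j$ be the corresponding decompositions. Let $m_j=\dim_{K_j}V_j^{\mathrm{odd}}-\dim_{K_j}V_j^{\mathrm{even}}$. Then
\[
\sum\nolimits_jm_j\Tr_{K_j/K}(z)=nd\sum\nolimits_j\Tr_{K_j/K}(z)
\]
for all $z\in Z$, and hence for all $z\in K\otimes Z$. Therefore $m_j=nd$ for all $j$. But $C_j$ has degree $nd$, and so the $K_j$-dimension of every $C_j$-module is divisible by $nd$ times the index of $C_j$. It follows that the index is $1$.
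\end{proof}

The Weil numbers in (\ref{adm}) change with $n$. The next lemma replaces them with numbers that do not.

\begin{lemma}\label{weightzero}
Let $\chi$ be admissible. For all $u\in U$ and all $n\ge1$,
\[
(f\chi_n,u)=\delta_{p^n}(u)\quad\text{in }\Br(K\otimes\Q[u]).
\]
\end{lemma}

\begin{proof}
Let $N$ be an even multiple of $n$, so large that $uq^{N/2}$ is an algebraic integer. Both $uq^{N/2}$ and $q^{N/2}$ are Weil $q^N$-numbers of weight one. On subtracting the identities (\ref{adm}) for them, we find that $(\chi_N,u)=\delta_{q^N}(u)$. Now multiply by $fN/n$.
\end{proof}

\section{The answer to the question of Kontsevich}

In this section $r$ is a prime number. For a character $\psi\colon\Gamma_K\to\Z_r$ and an integer $c\ge1$, we consider the condition
\begin{equation}\label{star}
c\cdot(\psi_n,u)=c\cdot\delta_{p^n}(u)\ \text{ in }\Br(K\otimes\Q[u]),\quad\text{for all }u\in U\text{ and all powers }n\text{ of }r.
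\end{equation}
If $\chi$ is admissible, then $\psi=f\chi^{(r)}$ satisfies it with $c=1$, by Lemma \ref{weightzero}.

\subsection{Number fields}

\begin{proposition}\label{nf}
If $K$ is a number field, then no pair $(\psi,c)$ satisfies \textup{(\ref{star})}.
\end{proposition}

\begin{proof}
Suppose that $(\psi,c)$ does. Let $E$ be a nonarchimedean completion of $K$, and let $u\in U_E$. On taking invariants at $E$ and using (\ref{inv}) and (\ref{delta}), we find that
\[
c\cdot\bigl(\psi(\rec_Eu)-\lambda_E(u)\bigr)\in n\Z_r
\]
for every power $n$ of $r$. Therefore $\psi(\rec_Eu)=\lambda_E(u)$. Both sides are continuous in $u$. By Lemma \ref{dense}, the equality holds on $\mathcal O_E^\times$, and it holds on all of $E^\times$ when $E$ is $p$-adic.

Since $\lambda_E$ vanishes on units, $\psi$ is unramified at every finite prime of $K$. It therefore factors through the narrow class group, which is finite, and so $\psi=0$. But $\psi(\rec_Ep)=[E:\Q_p]\ne0$ when $E$ is $p$-adic.
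\end{proof}

\subsection{Finitely generated fields and their algebraic extensions}

\begin{lemma}\label{fg}
If $K$ is finitely generated over $\Q$, then no $\psi$ satisfies \textup{(\ref{star})} with $c=1$.
\end{lemma}

\begin{proof}
Write $K$ as the function field of a smooth geometrically connected variety $V$ over a number field $K_1$. We first show that every character $\psi\colon\Gamma_K\to\Z_r$ comes from $\Gamma_{K_1}$.

The inertia group at a prime divisor of $V$ is $\hat\Z(1)$, and the decomposition group acts on it through the cyclotomic character. The $r$-adic component of this character is nontrivial because the residue field is finitely generated. As $\psi$ is invariant under conjugation and $\Z_r$ is torsion-free, $\psi$ kills the inertia group. By purity, it factors through $\pi_1(V)^{\mathrm{ab}}$. The kernel of the surjection $\pi_1(V)^{\mathrm{ab}}\to\Gamma_{K_1}^{\mathrm{ab}}$ is finite (Katz and Lang 1981, Theorem 1), and so $\psi$ comes from a character $\psi'$ of $\Gamma_{K_1}$.

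Let $c$ be the degree of a closed point of $V$, and let $K'$ be a finite extension of $K_1$. A class in $\Br(K')$ that becomes zero in the function field of $V_{K'}$ is zero in $\Br(V_{K'})$, because $V_{K'}$ is regular. It is therefore killed by $c$. Hence, if $\psi$ satisfies (\ref{star}) with the constant $1$, then $(\psi',c)$ satisfies (\ref{star}) over $K_1$. This contradicts Proposition \ref{nf}.
\end{proof}

\begin{theorem}\label{thmA}
Let $K$ be an algebraic extension of a finitely generated field $K_0$. If $\Chow(k)$ has a realization over $K$, then the supernatural number $[K:K_0]$ is divisible by every positive integer. In particular, there is no Weil cohomology theory on $\mathcal A(k)$, and no fibre functor on $\Mot(k)$, with values in a finitely generated field.
\end{theorem}

\begin{proof}
Suppose that $r^\infty$ does not divide $[K:K_0]$. After replacing $K_0$ with a finite extension, we may assume that every finite subextension $K'$ of $K/K_0$ has degree prime to $r$. By \ref{necessary} and \ref{weightzero}, there is a character $\psi\colon\Gamma_K\to\Z_r$ satisfying (\ref{star}) with $c=1$.

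Let $n$ be a power of $r$. The character $\psi_n$ is the restriction of a character $\psi_n'$ of some $\Gamma_{K'}$. The element
\[
\phi_n=[K':K_0]^{-1}\Cor_{K'/K_0}(\psi'_n)\in H^1(K_0,\Z/n\Z)
\]
is unchanged when $K'$ is enlarged, and so it depends only on $\psi_n$. The $\phi_n$ are compatible, and they define a character $\phi\colon\Gamma_{K_0}\to\Z_r$.

Let $u\in U$. For $K'$ sufficiently large, $(\psi'_n,u)=\delta_{p^n}(u)$ in $\Br(K'\otimes\Q[u])$. On applying corestriction and dividing by $[K':K_0]$, we find that $(\phi_n,u)=\delta_{p^n}(u)$ in $\Br(K_0\otimes\Q[u])$. This contradicts Lemma \ref{fg}.
\end{proof}

A fibre functor on a category of motives based on a larger class of varieties restricts to one on $\Mot(k)$. Thus the answer to Kontsevich's question is negative for every class containing $\mathcal A(\F_p)$.

\subsection{Motives of weight zero}

Let $\Mot_0(k)$ be the category of abelian motives of weight zero. This is the category for which Milne (2006) considers the question.

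\begin{corollary}
The category $\Mot_0(k)$ has no fibre functor over a finitely generated field.
\end{corollary}

\begin{proof}
Let $\omega_0$ be a fibre functor over such a field $K$. Its extensions to $\Mot(k)$ form a gerbe banded by the weight torus $\Gm$ (see \ref{ext}). Let $N$ be $h^1$ of an elliptic curve over $k$. Then $Q=\omega_0(N\otimes N^\vee)$ is a quaternion algebra over $K$, and after a quadratic extension of $K$ we may assume that it contains an idempotent $e$ of rank one. For an extension $\omega$ over $R$, we have $R\otimes_KQ=\End(\omega(N))$. Hence $e\,\omega(N)$ is an invertible $R$-module on which $\Gm$ acts with weight one. By Lemma \ref{neutral}, $\omega_0$ has an extension over $K$, which contradicts Theorem \ref{thmA}.
\end{proof}

\section{Construction of the fibre functors}

\subsection{The fundamental group of $\Mot(k)$}

The Hodge conjecture holds for complex abelian varieties of CM-type (OpenAI 2026, Theorem 1.1). By Milne 1999, this implies the full Tate conjecture, including the equality of homological and numerical equivalence, for abelian varieties over finite fields (see Milne 2026, 3.1). We use it through the following consequence (Milne 1994, \S2).

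\begin{para}\label{tate}
The fundamental group of $\Mot(k)$ is the group of multiplicative type with character group $W(q)$. For a fibre functor $\omega$ over a $\Qal$-algebra and a motive $N$, the module $\omega(N)$ is the sum of the eigenspaces of $F$, and the group acts on the $\varpi$-eigenspace through the character $\varpi\in W(q)$.
\end{para}

For a $\Gamma_\Q$-stable subgroup $W$ of $W(q)$, let $\Mot(W)$ be the category of motives whose eigenvalues lie in $W$. Its fundamental group has character group $W$. For example, $\Mot(\mu_n)$ is the category of Artin motives split by $k_n$. It is generated by $R_n$, and it is the category of representations of $\Z/n\Z$. Each character $\chi\colon\Gamma_K\to\Z/n\Z$ therefore defines a fibre functor $\omega_\chi$ on $\Mot(\mu_n)$ such that $(\omega_\chi(R_n),F)$ has character $\chi$. Up to isomorphism, every $K$-valued fibre functor arises in this way. Similarly, a character with values in $\hat\Z$ defines a fibre functor on $\Mot(\mu_\infty)$.

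\subsection{Finitely generated categories}

\begin{para}\label{standard}
We say that a $\Gamma_\Q$-stable subgroup $W$ of $W(q)$ is \emph{standard of level $n$} if its torsion subgroup is $\mu_n$ and its image in $X$ is a standard subgroup $Y=Y(M,s)$.

Every finite subset of $W(q)$ lies in such a group. To see this, choose any standard $Y$ containing its image, and adjoin lifts of generators of $Y$. The group generated by the conjugates of the resulting set is finitely generated, and so its torsion subgroup is finite.

Let $W$ be standard of level $n$. For $j=0,1$, choose $\varpi_j\in W$ mapping to $x_j$, and put $\pi_j=\varpi_j^n$. Then $\pi_j$ is a Weil $q^n$-number of weight one. It is an algebraic integer because its slopes lie in $\{\frac12,\frac12\pm\frac1s\}$. An element $\gamma$ of $\Gamma_\Q$ fixes $x_j$ if and only if $\gamma\varpi_j/\varpi_j\in\mu_n$, that is, if and only if it fixes $\pi_j$. Thus $\Q[\pi_0]=\Q$ and $\Q[\pi_1]=Z$.
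\end{para}

\begin{proposition}\label{finite}
Let $W$ be standard of level $n$, and let $\chi\colon\Gamma_K\to\Z/n\Z$ be a character such that
\[
(\chi,\pi_j)=\delta_{q^n}(\pi_j)\quad\text{in }\Br(K\otimes\Q[\pi_j]),\qquad j=0,1.
\]
Then $\omega_\chi$ extends to a $K$-valued fibre functor on $\Mot(W)$.
\end{proposition}

\begin{proof}
The extensions of $\omega_\chi$ form a gerbe banded by $(P_Y)_K$. We apply Lemma \ref{neutral} to the exact sequence in Lemma \ref{torus}(a). For this, we need invertible modules on which $P_Y$ acts through $x_0$ and $x_1$.

Fix $j$, and let $Z_j=\Q[\pi_j]$. The eigenvalues of $F$ on $N(\pi_j)$ are $n$th roots of conjugates of $\pi_j$. They have the form $\zeta\cdot\gamma\varpi_j$ with $\zeta\in\mu_n$ and $\gamma\in\Gamma_\Q$, and so $N(\pi_j)$ lies in $\Mot(W)$. Form the algebra $C(\pi_j)$ of (\ref{C}) with $L_n=\omega_\chi(R_n)$. By hypothesis, it is a matrix algebra of degree $nd$ over $K\otimes Z_j$. Choose in it an idempotent $e_j$ of rank one.

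Let $\omega$ be an extension of $\omega_\chi$ over $R$. As in \ref{module}, $\omega(N(\pi_j))$ is a module over $R\otimes_KC(\pi_j)$, and isomorphisms of extensions respect this structure. It is projective over $R$, and hence over the \'etale $R$-algebra $R\otimes Z_j$. The trace computation in the proof of Proposition \ref{necessary}, applied over the residue fields of $R$, shows that its rank over $R\otimes Z_j$ is $nd$. Therefore
\[
\mathcal L_j(\omega)=e_j\,\omega(N(\pi_j))
\]
is an invertible $R\otimes Z_j$-module.

To compute the action of $P_Y$ on it, we may assume that $R$ is a $\Qal$-algebra. On the summand of $\omega(N(\pi_j))$ where $Z_j$ acts through the embedding $\gamma$, the eigenvalues of $F$ lie in $\mu_n\cdot\gamma\varpi_j$. By \ref{tate}, $P_Y$ acts on this summand through $\gamma x_j$. This says that $P_Y$ acts on $\mathcal L_j(\omega)$ through $x_j\colon P_Y\to\Res_{Z_j/\Q}\Gm$. Hence Lemma \ref{neutral} applies with $\mathcal L=\mathcal L_0\times\mathcal L_1$.
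\end{proof}

\subsection{Passage to the limit}

\begin{theorem}\label{thmB}
Every admissible character $\chi\colon\Gamma_K\to\hat\Z$ is the character of a $K$-valued fibre functor on $\Mot(k)$. Two fibre functors with the same character are isomorphic on every finitely generated tannakian subcategory. In particular, the following conditions on $K$ are equivalent:
\begin{enumerate}
\item $K$ is the coefficient field of a Weil cohomology theory on $\mathcal A(k)$;
\item $\Mot(k)$ has a $K$-valued fibre functor;
\item $\Gamma_K$ has an admissible character.
\end{enumerate}
\end{theorem}

\begin{proof}
The group $W(q)$ is countable. By \ref{standard}, it is a union of standard subgroups $W_1\subset W_2\subset\cdots$ whose images $Y_i=Y(M_i,s_i)$ satisfy $M_i\subset M_{i+1}$ and $2s_i\mid s_{i+1}$. Let $n_i$ be the level of $W_i$, and let $\mathcal E_i$ be the gerbe of extensions of $\omega_\chi|\Mot(\mu_{n_i})$ to $\Mot(W_i)$.

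By Proposition \ref{finite}, each $\mathcal E_i$ has an object $y_i$ over $K$. Two objects of $\mathcal E_{i+1}$ over $K$ differ by a class in $H^1(K,P_{Y_{i+1}})$, and so Lemma \ref{torus}(b) shows that their restrictions to $\mathcal E_i$ are isomorphic.

Let $z_i$ be the restriction of $y_{i+1}$ to $\mathcal E_i$. Both $z_{i+1}$ and $y_{i+1}$ are objects of $\mathcal E_{i+1}$, and so the restriction of $z_{i+1}$ is isomorphic to $z_i$. A choice of such isomorphisms glues the $z_i$ to a fibre functor on $\Mot(k)=\bigcup\Mot(W_i)$, and its character is $\chi$.

Any two fibre functors with character $\chi$ give objects of $\mathcal E_{i+1}$, and so they are isomorphic on $\Mot(W_i)$ for all $i$. This proves the first two statements and the implication (c)$\Rightarrow$(b). We noted (b)$\Rightarrow$(a) in \S2.1, and (a)$\Rightarrow$(c) is Proposition \ref{necessary}.
\end{proof}

\section{Coefficient fields algebraic over $\Q$}

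In this section $K$ is algebraic over $\Q$. For a place $v$ of $K$ above a prime $l$, let $K_v$ be the union of the completions of the number fields in $K$. We say that $v$ is \emph{$r$-finite} if $r^\infty$ does not divide $[K_v:\Q_l]$.

We use two standard facts (cf.\ Serre 1964, II 3.3). If $v$ is not $r$-finite, then the Brauer groups of the algebraic extensions of $K_v$ have no $r$-torsion. A Brauer class over an algebraic extension of $\Q$ is zero if it is zero at every place. The second fact follows from the case of number fields: if a class is nonzero, then the finite sets of places at which it is nonzero in the finite layers have a nonempty inverse limit.

\begin{theorem}\label{local}
A character $\chi\colon\Gamma_K\to\hat\Z$ is admissible if and only if $K$ has no real place and, for every prime $r$ and every $r$-finite place $v$,
\begin{enumerate}
\item $\chi^{(r)}$ is unramified at $v$, and
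\item $f\chi^{(r)}=\deg^{(r)}$ on $\Gamma_{K_v}$ if $v$ divides $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\chi$ be admissible. It kills all elements of order $2$, and so $(\chi_2,q)$ is zero at every real place of $K$. As $\delta_{q^2}(q)$ is nonzero over $\R$, there is no real place.

Let $v$ be $r$-finite, let $\psi=f\chi^{(r)}$, and let $n$ be a power of $r$. Choose a finite extension $E\subset K_v$ of $\Q_l$ such that $[K_v:E]$ is prime to $r$ and $\psi_n|\Gamma_{K_v}$ extends to a character $\psi'\colon\Gamma_E\to\Z/n\Z$. For $u\in U_E$, Lemma \ref{weightzero} shows that $(\psi',u)=\delta_{p^n}(u)$ in $\Br(K_v)$. Both sides are killed by $n$, and so they are already equal in $\Br(E)$. By Lemma \ref{dense},
\[
\psi'\circ\rec_E\equiv\lambda_E\pmod n
\]
on $\mathcal O_E^\times$, and on $E^\times$ if $l=p$. Thus $\psi'$ is unramified, and it equals $\deg$ modulo $n$ if $l=p$. Since $n$ is arbitrary and $\Z_r$ is torsion-free, this proves (a) and (b).

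For the converse, it suffices to check the $r$-primary part of (\ref{adm}) at each nonarchimedean place $w$ of each factor $K'$ of $K\otimes\Q[\pi]$. We may assume that the place $v$ below $w$ is $r$-finite.

If $v\nmid p$, then both sides are zero, because $\pi$ is a unit and $\chi^{(r)}$ is unramified. If $v\mid p$, then by (b) there is a finite extension $E\subset K'_w$ of $\Q_p$ containing $\pi$ such that $\deg^{(r)}(\Gamma_E)\subset f\Z_r$. On $\Gamma_{K'_w}$, the character $\chi^{(r)}$ is the restriction of the character $\deg^{(r)}/f$ of $\Gamma_E$. By (\ref{inv}) and (\ref{delta}), both sides then come from the class in $\Br(E)$ with invariant $\lambda_E(\pi)/(fn)\in\Q_r/\Z_r$.
\end{proof}

Theorems \ref{thmB} and \ref{local} describe the algebraic coefficient fields without reference to Weil numbers.

\begin{example}\label{zero}
Suppose that $K$ has no real place and that $[K_v:\Q_p]$ is divisible by every positive integer for all $v\mid p$. Then $\chi=0$ is admissible, and so $K$ is a coefficient field for every $k$.
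\end{example}

\section{Finitely generated categories of motives over $\F_p$}

Until \S6.3, we take $k=\F_p$.

\subsection{Totally imaginary fields}

\begin{lemma}\label{norm}
Let $K$ be a totally imaginary number field, and let $M$ be a CM-field, finite and Galois over $\Q$, containing $\mu_n$. If $a\in K^\times$ is an $n$th power in $KM$, then $\Nm_{K/\Q}(a)$ is an $n$th power in $\Q$.
\end{lemma}

\begin{proof}
Let $K_0=K\cap M$, so that $\Gal(KM/K)=\Gal(M/K_0)$. Write $a=z^n$ with $z\in KM$. The cocycle $\gamma\mapsto\gamma z/z$ takes values in $\mu_n\subset M^\times$. By Hilbert's Theorem 90, it equals $\gamma\mapsto\gamma z_0/z_0$ for some $z_0\in M^\times$, and then $z/z_0\in K$. We may therefore assume that $z\in M$ and $a\in K_0$.

The field $K_0$ is stable under $\iota$, and the fixed subfield $K_0^+$ is totally real. The number $y=z\bar z$ is totally positive, and $y^n=a\bar a$ lies in $K_0^+$. A conjugate of $y$ over $K_0^+$ is a positive real number with the same $n$th power, and so $y\in K_0^+$. Now
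\[
\Nm_{K/\Q}(a)^2=\Nm_{K/\Q}(a\bar a)=\Nm_{K_0^+/\Q}(y)^{n[K:K_0^+]}.
\]
As $K$ is totally imaginary, $[K:K_0^+]$ is even and $\Nm_{K/\Q}(a)$ is positive. The statement follows on taking positive square roots.
\end{proof}

\begin{proposition}\label{char}
Let $K$, $M$, and $n$ be as in the lemma. There is a character $\chi\colon\Gamma_K\to\Z/n\Z$ such that
\begin{enumerate}
\item $\chi\circ\rec_{K_v}\equiv\lambda_{K_v}\pmod n$ for all $v\mid p$;
\item every finite prime at which $\chi$ ramifies splits completely in $KM$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ be the group of $a\in K^\times$ such that $n\mid\ord_v(a)$ for all finite $v\nmid p$. The group $S/K^{\times n}$ is finite. If $a\in S$ is not an $n$th power in $KM$, then $KM[a^{1/n}]$ is a Galois extension of $K$ strictly larger than $KM$. By the Chebotarev density theorem, there are then infinitely many primes $v$, split completely in $KM$, such that $a\notin K_v^{\times n}$. Hence there is a finite set $T$ of primes, split completely in $KM$ and not dividing $p$, with the following property: an element of $S$ that is an $n$th power in $K_v$ for all $v\in T$ is an $n$th power in $KM$.

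Let $J$ be the id\`ele group of $K$. Let $J_T$ be the open subgroup of id\`eles that are units at all finite $v\nmid p$ and $n$th powers at all $v\in T$. Define
\[
\lambda\colon J_T\to\Z/n\Z,\qquad\lambda(j)=\sum\nolimits_{v\mid p}\lambda_{K_v}(j_v).
\]
Suppose that $j\in J_T$ equals $ab^n$ with $a\in K^\times$ and $b\in J$. Then $a$ lies in $S$ and is an $n$th power at the primes of $T$, and so it is an $n$th power in $KM$. By Lemma \ref{norm}, $\lambda(j)=\ord_p\Nm_{K/\Q}(a)=0$ in $\Z/n\Z$.

Thus $\lambda$ defines a character of an open subgroup of $J/K^\times J^n$. It extends to the whole group because $\Z/n\Z$ is injective as a module over itself. By class field theory, the extension corresponds to a character $\chi$ of $\Gamma_K$. This character satisfies (a) and is unramified at the finite primes outside $T$.
\end{proof}

\begin{theorem}\label{thmC}
Let $K$ be a number field. Every finitely generated tannakian subcategory of $\Mot(\F_p)$ has a $K$-valued fibre functor if and only if $K$ is totally imaginary.
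\end{theorem}

\begin{proof}
Let $K$ be totally imaginary. It suffices to treat $\Mot(W)$ with $W$ standard, say of level $n$. Let $M$ be a CM-field, finite and Galois over $\Q$, containing all the elements of $W$. Choose $\chi$ as in Proposition \ref{char}. By Proposition \ref{finite}, we have to show that $(\chi,\pi_j)$ and $\delta_{p^n}(\pi_j)$ have the same invariant at each nonarchimedean completion $E$ of a factor of $K\otimes\Q[\pi_j]$.

Let $v$ be the prime of $K$ defined by $E$. If $v\mid p$, then both invariants equal $\lambda_E(\pi_j)/n$. If $v\nmid p$, then the second invariant is zero. The first is zero when $\chi$ is unramified at $v$, because $\pi_j$ is a unit. When $\chi$ is ramified at $v$, the field $E$ contains a copy of $M$. Every conjugate of $\pi_j$ is an $n$th power in $M$, and so the first invariant is again zero.

The converse is Serre's argument. The endomorphism algebra of the abelian surface $A$ with Weil number $\sqrt p$ is a quaternion algebra over $\Q[\sqrt p]$ that is nonsplit at both real places. A $K$-valued fibre functor sends $h^1(A)$ to a module over this algebra of rank $2$ over $K\otimes\Q[\sqrt p]$, which is impossible when $K$ has a real place.
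\end{proof}

In particular, every finitely generated subcategory of $\Mot(\F_p)$ has a fibre functor over $\Q[i]$, although $\Mot(\F_p)$ itself has none over any number field.

\subsection{A question of Milne}

Let $M$ be a CM-field, finite and Galois over $\Q$, with $m$ roots of unity, and let $n$ be a sufficiently divisible positive integer. Let $U(M,n)$ be the group of $u\in U$ such that $u^n\in M$ and $n\mid\lambda_{M_w}(u^n)$ for all $w\mid p$. Milne (2006, Question 6.5) asks whether there always exists a cyclic extension $L/\Q$ of degree $mn$ such that
\begin{enumerate}
\item $p$ is inert in $L$;
\item for all $u\in U(M,n)$, the number $u^{mn}$ is a local norm from $\Q[u^{mn}]\otimes L$ at each prime of $\Q[u^{mn}]$ that ramifies in this algebra.
\end{enumerate}
He shows that this is equivalent to the existence of a $\Q$-valued fibre functor on $\Mot(U(M,n))$ (ibid., 5.2).

\begin{proposition}\label{q65}
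Let $p\equiv1\bmod8$. If $M$ contains $\Q[i,\sqrt p]$, then there is no such $L$, whatever the value of $n$.
\end{proposition}

\begin{proof}
Write $p=\alpha\bar\alpha$ in $\Z[i]$, and let $u=\alpha/\sqrt p$. Then $u\in U\cap M\subset U(M,n)$. The number $u^2=\alpha/\bar\alpha$ is not a root of unity, and so $\Q[u^{mn}]=\Q[i]$.

Suppose that $L$ exists, and let $\chi\colon\Gamma_\Q\to\Z/mn\Z$ be a surjective character defining it. Since $4\mid m$, the quadratic subfield $\Q[\sqrt d]$ of $L$ lies in a cyclic quartic field. We may therefore take $d$ to be a positive square-free integer that is a sum of two squares.

Let $l$ be an odd prime dividing $d$. Then $l\equiv1\bmod4$, so that $\Q[i]$ embeds in $\Q_l$. Moreover, $l$ ramifies in $L$, and so $l\ne p$. Condition (b) gives
\[
0=\chi(\rec_{\Q_l}u^{mn})=\tfrac{mn}{2}\,\chi(\rec_{\Q_l}u^2).
\]
Hence $\chi(\rec_{\Q_l}u^2)$ is even, which means that the unit $u^2=\alpha^2/p$ is a norm from the ramified extension $\Q_l[\sqrt d]$. It follows that $p$ is a square modulo $l$. By quadratic reciprocity, $l$ is a square modulo $p$.

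As $2$ is also a square modulo $p$, so is $d$. Thus $p$ splits in $\Q[\sqrt d]$, which contradicts (a).
\end{proof}

\subsection{Complements}

\paragraph{Theorem \ref{thmA} is sharp.}
A standard argument shows that every field $K$ of dimension $\le1$ is the coefficient field of a Weil cohomology theory on \emph{all} smooth projective varieties over $k$. The category of their numerical motives is tannakian (Jannsen 1992), and it is the union of a sequence of finitely generated subcategories. The extensions of a fibre functor from one term of the sequence to the next form a gerbe banded by an affine algebraic group. Such a gerbe has an object over $K$ (Springer 1966, 3.5), and so induction gives a fibre functor on the union. This applies to the cyclotomic $\hat\Z$-extension of $\Q[i]$ (Serre 1964, II 3.3). By Theorem \ref{thmA}, no proper subextension of it is a coefficient field.

\paragraph{Other varieties.}
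If the full Tate conjecture holds for all smooth projective varieties over finite fields, then every numerical motive over $k$ is abelian (Milne 1994, 2.7). In that case, Theorems \ref{thmB} and \ref{thmC} hold for the category of all motives. Theorem \ref{thmA} applies to that category without any hypothesis.

\section*{References}
\addcontentsline{toc}{section}{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}

\item Andr\'e, Y. 2004. \emph{Une introduction aux motifs}. Panoramas et Synth\`eses 17, Soc.\ Math.\ France.

\item Deligne, P. 1990. Cat\'egories tannakiennes. In \emph{The Grothendieck Festschrift}, Vol.\ II, 111--195. Birkh\"auser.

\item Deligne, P. and Milne, J. S. 1982. Tannakian categories. In Lecture Notes in Math.\ 900, 101--228. Springer.

\item Jannsen, U. 1992. Motives, numerical equivalence, and semi-simplicity. \emph{Invent.\ Math.} 107:447--452.

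\item Kahn, B. 2016. Fonctions z\^eta et $L$ de vari\'et\'es et de motifs. arXiv:1512.09250.

\item Katz, N. M. and Lang, S. 1981. Finiteness theorems in geometric classfield theory. \emph{Enseign.\ Math.} 27:285--319.

\item Langlands, R. P. and Rapoport, M. 1987. Shimuravariet\"aten und Gerben. \emph{J.\ Reine Angew.\ Math.} 378:113--220.

\item Milne, J. S. 1994. Motives over finite fields. In \emph{Motives}, Proc.\ Sympos.\ Pure Math.\ 55, Part 1, 401--459.

\item Milne, J. S. 1999. Lefschetz motives and the Tate conjecture. \emph{Compositio Math.} 117:45--76.

\item Milne, J. S. 2003. Gerbes and abelian motives. Preprint.

\item Milne, J. S. 2006. Motives over $\F_p$. arXiv:math/0607569.

\item Milne, J. S. 2007. Quotients of Tannakian categories. \emph{Theory Appl.\ Categ.} 18:654--664.

\item Milne, J. S. 2026. On the Hodge, Tate, and standard conjectures for abelian varieties. arXiv:2612.32557.

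\item OpenAI 2026. The rational Hodge conjecture for CM abelian varieties. Preprint, github.com/openai/math.

\item Scholl, A. J. 1994. Classical motives. In \emph{Motives}, Proc.\ Sympos.\ Pure Math.\ 55, Part 1, 163--187.

\item Serre, J.-P. 1962. \emph{Corps locaux}. Hermann.

\item Serre, J.-P. 1964. \emph{Cohomologie galoisienne}. Lecture Notes in Math.\ 5. Springer.

\item Springer, T. A. 1966. Nonabelian $H^2$ in Galois cohomology. In Proc.\ Sympos.\ Pure Math.\ 9, 164--182.

\item Tate, J. 1968. Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini (d'apr\`es T. Honda). \emph{S\'eminaire Bourbaki}, Exp.\ 352.

\item Waterhouse, W. C. and Milne, J. S. 1971. Abelian varieties over finite fields. In Proc.\ Sympos.\ Pure Math.\ 20, 53--64.

\end{list}}

\end{document}
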